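\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\calclayout

\title{Lifting non-crossing partitions to Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{exm}[lem]{Example}
\numberwithin{equation}{section}

\newcommand{\NC}{\operatorname{NC}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Sal}{\operatorname{Sal}}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\def\a{\alpha}
\def\b{\beta}
\def\s{\sigma}

\begin{document}

\begin{abstract}
We show that, for any Coxeter group of finite rank and any Coxeter element, the interval complex of the non-crossing partitions is homotopy equivalent to the Salvetti complex. In particular, every dual Artin group is canonically isomorphic to the Artin group. Moreover, each non-crossing partition determines an embedding of Artin groups, and the poset of non-crossing partitions is always EL-shellable.
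\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Coxeter element $c$ of a Coxeter group $W$ determines the poset $\NC(W,c)$ of non-crossing partitions, which is the interval between $1$ and $c$ in the absolute order. For the Weyl group of a hereditary algebra, the maximal chains of this poset are the complete exceptional sequences. For a finite Coxeter group, the poset provides a second presentation of the Artin group $A(W)$ \cite{Be2003,BW2002}.

Hubery and Krause proved that a morphism of generalised Cartan lattices induces an embedding of Weyl groups, and that this embedding identifies one poset of non-crossing partitions with a lower interval in the other \cite[Theorem~1.1]{HK2016}. Wegener \cite{We2026} recently removed the crystallographic hypothesis: in any Coxeter group, a non-crossing partition $w$ is a Coxeter element of the subgroup $W_w$ generated by the reflections below it.

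We lift these results to Artin groups. The difficulty is already visible for a single reflection. It can be reached from the simple reflections by many sequences of Hurwitz moves, and each sequence proposes a lift to $A(W)$. The following result, which combines Theorems~\ref{th:iso} and \ref{th:embed}, says among other things that all these lifts agree.

\begin{thm}\label{th:A}
Let $(W,S)$ be a Coxeter system of finite rank and $c$ a Coxeter element.
\begin{enumerate}
\item There is a unique map $\NC(W,c)\to A(W)$, $w\mapsto\mathbf w$, which sends each $s\in S$ to the corresponding standard generator and satisfies $\mathbf w=\mathbf u\mathbf v$ whenever $w=uv$ and $u\le w$. These equations are defining relations for $A(W)$.
\item For $w\in\NC(W,c)$ the inclusion $W_w\to W$ lifts to an injective homomorphism $A(W_w)\to A(W)$ which is compatible with the maps in \emph{(1)}.
\item The image of this homomorphism is a retract of the preimage of $W_w$ in $A(W)$.
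\end{enumerate}
\end{thm}

The group presented by the equations in (1) is the \emph{dual Artin group}, and (1) is the conjecture that it is canonically isomorphic to $A(W)$; see \cite[Question~5.4]{Pa2021} and \cite{OB2026}. This was known when $W$ is finite \cite{Be2003,BW2002}, affine \cite{MS2017}, or of rank three \cite{DPS2024}, for certain combinations of these \cite{Re2024}, and, by recent work of O'Brien \cite{OB2026}, when all Coxeter exponents are at least four. Part (2) shows that the Artin group is a functor on generalised Cartan lattices which takes every morphism to an embedding (Corollary~\ref{co:functor}). The subgroups $W_w$ are in general not parabolic.

The dual Artin group is the fundamental group of the \emph{interval complex} $K$, a quotient of the order complex of $\NC(W,c)$. The Artin group is the fundamental group of the Salvetti complex. One would like to compare the spaces themselves, and our main result (Theorem~\ref{th:main}) does this.

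\begin{thm}\label{th:B}
For every Coxeter system of finite rank and every Coxeter element, the interval complex $K$ is homotopy equivalent to the Salvetti complex. Moreover, $K$ deformation retracts onto the finite subcomplex formed by the interval complexes of the finite standard parabolic subgroups.
\end{thm}

This answers \cite[Questions~5.3 and 5.5]{Pa2021}. Beyond finite type it had been proved for affine groups by Paolini and Salvetti \cite{PS2021}, and in rank three by Delucchi, Paolini and Salvetti \cite{DPS2024}. It follows that $K$ is aspherical precisely when the $K(\pi,1)$ conjecture holds for $W$. A proof of that conjecture has been announced in \cite{OA2026}. We neither use nor reprove it, but together with Theorem~\ref{th:B} it shows that $K$ is always a classifying space for $A(W)$, which is \cite[Question~5.2]{Pa2021}.

The proof requires control of the topology of the poset itself (Theorem~\ref{th:EL}).

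\begin{thm}\label{th:C}
The poset $\NC(W,c)$ is EL-shellable. If $W$ has rank $n\ge2$, then its proper part is homotopy equivalent to a wedge of $(n-2)$-spheres, indexed by the non-crossing partitions which lie in no proper standard parabolic subgroup.
\end{thm}

EL-shellability was known in the finite, affine and rank three cases \cite{ABW2007,PS2021,DPS2024}, where covers are labelled by their reflections. Our labelling is different. It uses two refinements of the absolute order which Biane and Josuat-Verg\`es introduced for finite Coxeter groups \cite{BJ2019}.

Theorem~\ref{th:B} is proved by induction on the rank $n$, in three steps. A Morse argument on $\NC(W,c)$ controls the homology of the universal cover of $K$ up to degree $n-2$. In higher degrees this homology vanishes, because the Burau representation maps a deformation retract of the cover to a Euclidean building without folding adjacent chambers together. Finally, the Euler form assigns compatible signs to the walls that cross a simplex of $K$, and these signs define a map to the Salvetti complex.

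Several of the ideas have precursors. The induction in the last step is modelled on Schofield's induction for exceptional modules, see \cite{Ri1996}. The signs generalise the description of simple dual braids as Mikado braids in finite type \cite{DG2017,LQ2021}. Non-crossing partitions were embedded in spherical buildings in \cite{BM2010}. Apart from standard facts, our proofs rely on \cite{BDSW2014,IS2010,We2026} and on Deligne's theorem \cite{De1972}.

\section{Cartan spaces and non-crossing partitions}

In this section we set up a real version of the generalised Cartan lattices of \cite{HK2016} and state the results on reflection factorisations that we need.

\subsection*{Cartan spaces}

A \emph{Cartan space} of rank $n$ is a real vector space $V$ with a bilinear form $\langle-,-\rangle$ and an ordered basis $E=(e_1,\ldots,e_n)$ such that
\[ \langle e_i,e_i\rangle=1,\qquad \langle e_j,e_i\rangle=0,\qquad -\langle e_i,e_j\rangle\in\{2\cos(\pi/m)\mid m=2,3,\ldots\}\cup[2,\infty) \]
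for $i<j$. Set $(\xi,\eta):=\langle\xi,\eta\rangle+\langle\eta,\xi\rangle$, and $s_\a(\xi):=\xi-(\a,\xi)\a$ when $\langle\a,\a\rangle=1$. The reflections $s_i:=s_{e_i}$ form the set $S$ of a Coxeter system $(W,S)$, with Coxeter element $c:=s_1\cdots s_n$. Every Coxeter system of finite rank with a chosen Coxeter element arises in this way. We fix a Cartan space throughout.

Let $\Phi=\Phi^+\sqcup\Phi^-$ be the set of roots and $\ell$ the length function for $S$. For $\a\in\Phi^+$ we have $\ell(ws_\a)<\ell(w)$ if and only if $w(\a)<0$. For $J\subseteq E$ we write $V_J$ for the span of $J$ and $W_J$ for the standard parabolic subgroup; its roots are the roots in $V_J$.

A subgroup $W'$ generated by reflections has a canonical set $\Pi\subseteq\Phi^+$ of simple roots \cite{Deo1989,Dy1990}, see also \cite{BD2010}. The corresponding reflections are Coxeter generators for $W'$, the numbers $-(\a,\b)$ for distinct $\a,\b\in\Pi$ lie in the set displayed above, and each positive root of $W'$ is a non-negative combination of $\Pi$. Hence multiplying an element of $W'$ by a reflection in $W'$ increases the length in $W'$ if and only if it increases $\ell$. In particular,
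\begin{equation}\label{eq:bruhat}
x<y\text{ in the Bruhat order of }W'\quad\Longrightarrow\quad\ell(x)<\ell(y).
\end{equation}

\subsection*{Non-crossing partitions}

Let $\ell_T(w)$ be the least number of reflections with product $w$, and call a factorisation of this length \emph{reduced}. From now on $\le$ denotes the absolute order, so $u\le w$ means $\ell_T(u)+\ell_T(u^{-1}w)=\ell_T(w)$. We put $\NC:=\NC(W,c):=[1,c]$, and write $u\lessdot v$ if $v$ covers $u$. A cover is \emph{ascending} if $\ell(u)<\ell(v)$, and \emph{descending} otherwise. The \emph{Kreweras complement} $w':=w^{-1}c$ defines an anti-automorphism of $\NC$.

A \emph{Hurwitz move} replaces consecutive factors $(t,z)$ of a factorisation by $(z,ztz)$ or $(tzt,t)$.

\begin{thm}[{\cite{IS2010}, \cite[Theorem~1.3 and Proposition~2.2]{BDSW2014}}]\label{th:BDSW}
We have $\ell_T(c)=n$, and any two reduced factorisations of $c$ are related by Hurwitz moves. Each interval $[u,v]$ in $\NC$ has a maximal chain consisting of descending covers followed by ascending covers. \qed
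\end{thm}

For $w\in\NC$ let $W_w$ be the subgroup generated by the reflections $t\le w$, and let $\Pi(w)$ be its set of simple roots. The next result is due to Hubery and Krause for Weyl groups of symmetrisable Kac--Moody algebras, and to Wegener in general.

\begin{thm}[{\cite{HK2016}, \cite[Main Theorem]{We2026}}]\label{th:Wegener}
Let $w\in\NC$ and $r=\ell_T(w)$. We can write $\Pi(w)=\{\a_1,\ldots,\a_r\}$ such that $w=s_{\a_1}\cdots s_{\a_r}$. Any two reduced factorisations of $w$ are related by Hurwitz moves, and the factors of each one generate $W_w$. \qed
\end{thm}

Let $V_w$ be the span of $\Pi(w)$. It is also spanned by the roots of any reduced factorisation of $w$. If $c=s_{\a_1}\cdots s_{\a_n}$, then $\langle\a_j,\a_i\rangle=0$ for $i<j$, because this holds for $E$ and is preserved by Hurwitz moves. Thus the form is non-degenerate on each $V_w$, and for $u\le w=uv$ we have
\begin{equation}\label{eq:orth}
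V_w=V_u\oplus V_v\quad\text{and}\quad\langle V_v,V_u\rangle=0.
\end{equation}
Moreover $(V_w,\Pi(w))$ is a Cartan space with Coxeter group $W_w$, Coxeter element $w$, and poset of non-crossing partitions $[1,w]$. So any statement about $c$ can be applied to $w$.

\subsection*{The Burau representation}

Let $q$ be an element of a field extension of $\bbR$, and extend scalars to this field. For $w\in\NC$ there is a unique endomorphism $\rho_q(w)$ of $V$ such that
\[ \rho_q(w)\xi-\xi\in V_w\quad\text{and}\quad\langle\eta,\rho_q(w)\xi\rangle=-q\langle\xi,\eta\rangle\quad\text{for all }\xi\in V,\ \eta\in V_w. \]
For a reflection this is the map $\xi\mapsto\xi-(\langle\a,\xi\rangle+q\langle\xi,\a\rangle)\a$, which has determinant $-q$.

\begin{lem}\label{le:burau}
If $u\le w=uv$, then $\rho_q(w)=\rho_q(u)\rho_q(v)$. Hence $\rho_1(w)=w$ and $\rho_q(c)=qc$. In particular, $w$ is determined by $V_w$.
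\end{lem}

\begin{proof}
Put $\zeta=\rho_q(u)\rho_q(v)\xi$, so $\zeta-\xi\in V_w$. We use \eqref{eq:orth}. For $\eta\in V_u$ we get $\langle\eta,\zeta\rangle=-q\langle\rho_q(v)\xi,\eta\rangle=-q\langle\xi,\eta\rangle$. For $\eta\in V_v$ we get $\langle\eta,\zeta\rangle=\langle\eta,\rho_q(v)\xi\rangle=-q\langle\xi,\eta\rangle$. The remaining assertions follow.
\end{proof}

The case $q=1$ is \cite[Proposition~2.4]{HK2016}, and we will use it in the form
\begin{equation}\label{eq:cox}
\langle\eta,w(\xi)\rangle=\begin{cases}-\langle\xi,\eta\rangle&\text{if }\eta\in V_w,\\ \langle\eta,\xi\rangle&\text{if }\eta\in V_{w'}.\end{cases}
\end{equation}
By a \emph{coordinate function} we mean a member of the basis dual to $E$.

\begin{lem}\label{le:proj}
Let $\a\in\Phi^+$. If $c^{-1}(\a)<0$, then $\langle-,\a\rangle$ is a coordinate function. If $c(\a)<0$, then $\langle\a,-\rangle$ is a coordinate function.
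\end{lem}

\begin{proof}
If $c^{-1}(\a)<0$, then $\a=s_1\cdots s_{j-1}(e_j)$ for some $j$, and \eqref{eq:cox} gives $\langle e_i,\a\rangle=\delta_{ij}$. The second claim follows from the first, since $\langle\a,-\rangle=\langle-,-c(\a)\rangle$.
\end{proof}

\section{Two refinements of the absolute order}

Here we describe the ascending and the descending covers, extending results of \cite{BJ2019} to infinite Coxeter groups, and deduce that $\NC$ is EL-shellable.

\subsection*{Standard and sincere elements}

Let $v\in\NC$, written as in Theorem~\ref{th:Wegener}. Each $J\subseteq\Pi(v)$ determines a subword $v_J\le v$ with $\Pi(v_J)=J$. We call these elements \emph{standard} in $v$ and write $v_J\sqsubseteq v$. They form a Boolean lattice.

The \emph{support} in $v$ of an element $u\le v$ is the smallest $J\subseteq\Pi(v)$ whose span contains $V_u$. We then put $\cl_v(u):=v_J$, and $\bar u:=\cl_c(u)$. If $J=\Pi(v)$, we call $u$ \emph{sincere} in $v$ and write $u\ll v$. There is no cancellation in sums of positive roots, so
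\begin{equation}\label{eq:supp}
u\ll x\le v\quad\Longrightarrow\quad\cl_v(u)=\cl_v(x).
\end{equation}
Thus $\ll$ is transitive, as is $\sqsubseteq$.

\begin{lem}\label{le:closure}
Let $u\le v$ in $\NC$.
\begin{enumerate}
\item The element $\cl_v(u)$ is the unique $x$ with $u\ll x\sqsubseteq v$. It is order preserving as a function of $u$ and of $v$.
\item We have $u\sqsubseteq v$ if and only if there is a chain of ascending covers from $u$ to $v$, and $u\ll v$ if and only if there is a chain of descending covers from $u$ to $v$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J$ be the support of $u$ in $v$. Take a chain as in Theorem~\ref{th:BDSW}, descending from $u$ to $x$ and ascending from $x$ to $v$. In the Bruhat order of $W_v$ the element $x$ lies below $v$, so $x=v_I$ for some $I$. It also lies below $u$, so $I\subseteq J$. On the other hand $u\le x$ gives $J\subseteq I$. Therefore $x=\cl_v(u)$, and in particular $u\le\cl_v(u)$. Uniqueness and monotonicity now follow from \eqref{eq:supp}.

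This chain is ascending if $u\sqsubseteq v$ and descending if $u\ll v$. When $u\lessdot v$ it shows that an ascending cover satisfies $u\sqsubseteq v$ and a descending cover satisfies $u\ll v$. Transitivity completes the proof of (2).
\end{proof}

\begin{lem}\label{le:kreweras}
Let $u\lessdot v$. If the cover is descending, then $v'\sqsubseteq u'$. If $u\ll c$, then the converse holds, and $c$ sends each positive root of $W_{u'}$ to a positive root.
\end{lem}

\begin{proof}
Write $v=us_\a$ with $\a>0$, so $u'=s_\a v'$. Put $\b:=(u')^{-1}(\a)$, a root of $W_{u'}$ with $c(\b)=u(\a)$. The cover is descending if and only if $c(\b)<0$. By Lemma~\ref{le:closure} we have $v'\sqsubseteq u'$ if and only if $\b<0$.

Suppose that $\b>0$ and $c(\b)<0$. Then $\langle\b,\a\rangle\ge0$ by Lemma~\ref{le:proj}, whereas \eqref{eq:cox} gives $1=\langle\a,u'(\b)\rangle=-\langle\b,\a\rangle$. This contradiction proves the first claim.

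If $u\ll c$, then no coordinate function vanishes on $V_u$. As $\langle V_{u'},V_u\rangle=0$, Lemma~\ref{le:proj} shows that $c$ preserves the sign of each root of $W_{u'}$. This also gives the converse.
\end{proof}

\begin{prop}\label{pr:boolean}
For $u\in\NC$ the set $\{v\mid u\ll v\}$ is a Boolean lattice of rank $\ell_T(\bar u)-\ell_T(u)$, with greatest element $\bar u$, and all its covers are descending covers of $\NC$. The map $v\mapsto\Pi(v')$ is an anti-isomorphism onto the lattice of sets between $\Pi((\bar u)')$ and $\Pi(u')$.
\end{prop}

\begin{proof}
Suppose first that $u\ll c$. Then every element above $u$ is sincere in $c$. By the two lemmas, for $u\le x\le v$ we have $x\ll v$ if and only if $v'\sqsubseteq x'$, and all the assertions follow.

In general, $u\ll v$ implies $v\le\bar u$, so we obtain the first sentence by working in $\bar u$ instead of $c$. By Lemma~\ref{le:kreweras} the map $v\mapsto\Pi(v')$ takes values in the stated lattice. It is an order reversing embedding between finite posets of the same size, and hence an anti-isomorphism.
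\end{proof}

We also record the following consequence of \eqref{eq:bruhat}. Let $\a$ be a positive root of $W_v$, and let $\b\in\Pi(v)$ occur in $\a$ with non-zero coefficient. Then $s_\b$ occurs in each reduced word for $s_\a$ in $W_v$, so
\begin{equation}\label{eq:factor}
\b=\a\quad\text{or}\quad\ell(s_\b)<\ell(s_\a).
\end{equation}

\subsection*{Shellability}

An \emph{EL-labelling} assigns to each cover an element of a well-ordered set, in such a way that each interval has exactly one maximal chain with increasing labels, and this chain lexicographically precedes all others. The lexicographic order is then a shelling, and an open interval of length $r\ge2$ is homotopy equivalent to a wedge of $(r-2)$-spheres, one for each maximal chain with decreasing labels \cite{Bj1980,BW1996}. The proofs apply to infinite posets of finite length, since the chains are added along a well-order.

Choose a well-order on $\Phi^+$ in which $\a$ precedes $\b$ whenever $\ell(s_\a)<\ell(s_\b)$, and order $\{0,1\}\times\Phi^+$ lexicographically. We give $u\lessdot v$ the label
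\begin{align*}
(0,\a)&\quad\text{if it is descending and }\Pi(u')=\Pi(v')\sqcup\{\a\},\\
(1,\a)&\quad\text{if it is ascending and }\Pi(v)=\Pi(u)\sqcup\{\a\}.
\end{align*}
Note that $v$ is determined by $u$ and the label.

\begin{thm}\label{th:EL}
This is an EL-labelling of $\NC$. The maximal chains of $\NC$ with decreasing labels are in bijection with the elements $w\ll c$.
\end{thm}

\begin{proof}
Let $u<v$ and $x=\cl_v(u)$. In an increasing chain from $u$ to $v$ the descending covers come first, and by Lemma~\ref{le:closure} they end at $x$. By Proposition~\ref{pr:boolean} the descending chains from $u$ to $x$ correspond, via their labels, to the orderings of $\Pi(u')\setminus\Pi(x')$. Similarly the ascending chains from $x$ to $v$ correspond to the orderings of $\Pi(v)\setminus\Pi(x)$. So there is exactly one increasing chain.

By induction on the length of the interval, it remains to show that its first label is the least label of a cover $u\lessdot y\le v$. If such a cover is descending, then $y=\cl_y(u)\le x$, so its root lies in $\Pi(u')\setminus\Pi(x')$. This settles the case $x\ne u$. If $x=u$, then each such cover is ascending. Its root is a positive root of $W_v$ outside $V_u$, and so involves some $\b\in\Pi(v)\setminus\Pi(u)$. By \eqref{eq:factor} its label is at least $(1,\b)$, as required.

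Finally, a decreasing chain from $1$ to $c$ ascends to some $w\ll c$ and then descends. As above, each such $w$ occurs exactly once.
\end{proof}

\section{The interval complex}

In this section we study the homology of the interval complex, first in high degrees and then in low degrees.

\subsection*{The dual Artin group}

The \emph{interval complex} $K$ is the $\Delta$-complex whose $d$-simplices are the sequences $[x_1|\cdots|x_d]$ of elements $x_i\ne1$ whose \emph{product} $x=x_1\cdots x_d$ lies in $\NC$ and satisfies $\ell_T(x)=\sum_i\ell_T(x_i)$. The face map $\partial_0$ deletes $x_1$, the map $\partial_d$ deletes $x_d$, and for $0<i<d$ the map $\partial_i$ multiplies $x_i$ and $x_{i+1}$.

The simplices with product at most $w$ form a subcomplex $K(w)$, which is the interval complex of $(V_w,\Pi(w))$. We put
\[ \partial K(w):=\bigcup_{J\subsetneq\Pi(w)}K(w_J)\quad\text{and}\quad\partial K:=\partial K(c). \]
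By Lemma~\ref{le:closure} we have $K(w_I)\cap K(w_J)=K(w_{I\cap J})$.

The \emph{dual Artin group} $G:=\pi_1(K)$ has generators $\mathbf w$ for $w\in\NC$, and relations $\mathbf w=\mathbf u\mathbf v$ for $u\le w=uv$. It comes with homomorphisms $G\to W$ and $\deg\colon G\to\bbZ$, sending $\mathbf w$ to $w$ and to $\ell_T(w)$. The \emph{Artin group} $A(W)$ has generators $\mathbf s_1,\ldots,\mathbf s_n$ subject to the braid relations of $W$. The following is well known.

\begin{lem}\label{le:epi}
There is an epimorphism $A(W)\to G$ sending each $\mathbf s_i$ to $\mathbf s_i$.
\end{lem}

\begin{proof}
Suppose that $i<j$ and that $w=s_is_j$ has finite order $m$. Define reflections $t_k$ by $t_1=s_i$ and $t_kt_{k+1}=w$. In $G$ we have $\mathbf t_{k+2}=\mathbf w^{-1}\mathbf t_k\mathbf w$, and so $t_{m+1}=t_1$ yields the braid relation between $\mathbf s_i$ and $\mathbf s_j$. Hurwitz moves on the factorisations of $c$ lift to $G$, so the $\mathbf s_i$ generate $G$ by Theorem~\ref{th:BDSW}.
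\end{proof}

\subsection*{Homology in high degrees}

The universal cover $\widetilde K$ is the simplicial complex with vertex set $G$ and simplices $\{g,g\mathbf x_1,\ldots,g\mathbf x_1\cdots\mathbf x_d\}$, for $g\in G$ and $[x_1|\cdots|x_d]$ in $K$.

\begin{prop}\label{pr:top}
Let $n\ge2$. Then $H_i(\widetilde K)=0$ for all $i\ge n-1$.
\end{prop}

\begin{proof}
We start with a Morse argument in the style of \cite{BB1997}. Let $\widetilde K_{[a,b]}$ be the full subcomplex on the vertices of degree between $a$ and $b$, where $b-a\ge n-1$. Vertices of equal degree are never adjacent. A vertex of degree $a-1$ or $b+1$ is joined to $\widetilde K_{[a,b]}$ along a copy of the order complex of $(1,c]$, which is a cone. It follows that $\widetilde K$ is homotopy equivalent to $Y:=\widetilde K_{[0,n-1]}$. Since $Y$ has dimension $n-1$, we only have to show that it carries no non-zero $(n-1)$-cycle.

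By Lemma~\ref{le:burau} we have a representation $\rho=\rho_q$ of $G$ over the field $\bbR((q))$. Put $\Lambda:=V\otimes\bbR[[q]]$. An $(n-1)$-simplex of $Y$ has vertices $g_0,\ldots,g_{n-1}$ with $\deg g_i=i$ and $g_i=g_{i-1}\mathbf t_i$, where $t_1\cdots t_n=c$ for some reflections $t_i$. As $\rho(\mathbf c)=qc$, the lattices $L_i:=\rho(g_i)\Lambda$ form a chain
\[ L_0\supset L_1\supset\cdots\supset L_{n-1}\supset qL_0 \]
with simple quotients. This is a chamber of the Euclidean building of $\mathrm{SL}_n(\bbR((q)))$, and $L_i$ is its vertex of type $i$; see \cite[Section~6.9]{AB2008}.

For a reflection $t=s_\a\le c$, the image of $\rho(\mathbf t)\Lambda$ in $\Lambda/q\Lambda=V$ is the kernel of $\langle\a,-\rangle$, and $\rho(\mathbf t)^{-1}\Lambda=\Lambda+\bbR q^{-1}\a$. Each of these lattices determines $t$. Consequently, if two $(n-1)$-simplices of $Y$ differ exactly in the vertex of degree $i$, then their lattices $L_i$ are different. These lattices have determinants of equal valuation, so they are not homothetic. The two chambers are therefore distinct and $i$-adjacent.

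Now take a non-zero $(n-1)$-cycle. Choose a simplex $\s$ in its support whose chamber has maximal gallery distance from a fixed base chamber. The Weyl group of the building is infinite, so the Weyl distance from the base chamber to this chamber has an ascent $i$. This means that all other $i$-adjacent chambers are further away. Hence the face of $\s$ opposite $g_i$ lies in no other simplex of the support, which is impossible for a cycle.
\end{proof}

\subsection*{Homology in low degrees}

We identify a poset with its order complex. Recall that an order preserving map $f\colon P\to P$ with $f(x)\ge x$ for all $x$, or with $f(x)\le x$ for all $x$, induces a homotopy equivalence $P\simeq f(P)$.

\begin{prop}\label{pr:low}
Let $n\ge2$ and let $M$ be a $\bbZ G$-module. Suppose that
\[ H_i(K(w),\partial K(w);M)=0\quad\text{for all }1<w<c\text{ and }i<\ell_T(w). \]
Then $H_i(K,\partial K;M)=0$ for all $i\le n-2$.
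\end{prop}

\begin{proof}
For a subposet $P\subseteq[1,c)$ put $K_P:=\bigcup_{w\in P}K(w)$. The simplices with product $c$ correspond to the chains in $(1,c)$, so
\[ H_i(K,K_{[1,c)};M)\cong\widetilde H_{i-2}((1,c);M). \]
This vanishes for $i\ne n$ by Theorem~\ref{th:EL}. It therefore suffices to treat the pair $(K_{[1,c)},\partial K)$.

Let $D(P)$ be the chain complex of the homotopy colimit of the $K(w)$ over $P$. This is the total complex of the double complex whose $p$-th column is
\[ \bigoplus_{w_0<\cdots<w_p\text{ in }P}C_*(K(w_0);M). \]
A simplex of $K$ with product $u$ contributes to its row the chain complex of $P_{\ge u}$ with coefficients in $M$. So the augmentation $D(P)\to C_*(K_P;M)$ is a quasi-isomorphism if $P_{\ge u}$ is empty or contractible for each $u\in\NC$. In that case we call $P$ \emph{good}.

The poset $[1,c)$ is good. So is the poset $P_0$ of standard elements other than $c$, by Lemma~\ref{le:closure}, and $K_{P_0}=\partial K$. List the non-standard elements $w_1,w_2,\ldots$ of $\NC$ in order of weakly increasing length $\ell$, and put $P_k:=P_{k-1}\cup\{w_k\}$. It is enough to show that $D(P_k)/D(P_{k-1})$ has no homology in degrees at most $n-2$.

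Write $w=w_k$ and $r=\ell_T(w)$. Let $P^-$ and $P^+$ consist of the elements of $P_{k-1}$ below and above $w$, respectively. Splitting each chain at $w$ gives
\begin{equation}\label{eq:tensor}
D(P_k)/D(P_{k-1})\cong\operatorname{Cone}\big(D(P^-)\to C_*(K(w);M)\big)\otimes\widetilde C_{*-1}(P^+;\bbZ).
\end{equation}

Consider the first factor. The elements $x\sqsubseteq w$ other than $w$ are shorter than $w$, so they lie in $P^-$. No $x\in P^-$ is sincere in $w$. Indeed, such an $x$ would be longer than $w$, hence standard in $c$, and \eqref{eq:supp} would give $w\le\bar w=\bar x=x$. So $\cl_w$ maps $P^-_{\ge u}$ onto its subposet of elements standard in $w$, and this subposet is empty or has least element $\cl_w(u)$. Thus $P^-$ is good and $K_{P^-}=\partial K(w)$. By hypothesis the first factor has no homology below degree $r$.

Now consider the second factor. The set $B:=\{v\mid w\ll v\}\setminus\{w,c\}$ consists of elements shorter than $w$, so $B\subseteq P^+$. No $v\in P^+$ satisfies $w\sqsubseteq v$. Indeed, such a $v$ would be longer than $w$, hence standard in $c$, and then $w$ would be standard too. So $v\mapsto\cl_v(w)$ maps $P^+$ onto $B$, and $P^+\simeq B$. We apply Proposition~\ref{pr:boolean}. If $\bar w\ne c$, then $B$ has greatest element $\bar w$ and is contractible. If $\bar w=c$, then $B$ is a sphere of dimension $n-r-2$. In both cases \eqref{eq:tensor} has no homology below degree $r+(n-r-1)=n-1$.
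\end{proof}

\section{Sign coherence}

A simplex of $K$ determines a sequence of chambers of $W$. We show in this section that the form $\langle-,-\rangle$ selects a sign for each wall separating two of them, compatibly with the face maps.

\subsection*{The cone of a simplex}

Let $\s=[x_1|\cdots|x_d]$. Put $g_i:=x_1\cdots x_i$ for $0\le i\le d$, and $x_{d+1}:=g_d'$. Let $N(\s)$ be the finite set of roots $\a$ for which the roots $g_i^{-1}(\a)$ do not all have the same sign. We define
\[ \Omega(\s):=\{\xi\in V\mid\langle\b,\xi\rangle\ge0\text{ for all }\b\in\Pi(x_1)\cup\cdots\cup\Pi(x_{d+1})\} \]
and $R(\s):=N(\s)\cap\Omega(\s)$. The roots $\b$ in this definition form a basis of $V$, so $\Omega(\s)$ is a simplicial cone and contains no line. We call $\s$ \emph{coherent} if $N(\s)=R(\s)\sqcup-R(\s)$.

\begin{exm}
In type $A_2$ let $t=s_1s_2s_1$, so $t'=s_1$. Then $\Omega[t]$ consists of the vectors $ae_1+be_2$ with $a\ge0$ and $a\ge b$, and $R[t]=\{e_1,e_1+e_2,-e_2\}$. These signs reflect the equation $\mathbf t=\mathbf s_1\mathbf s_2\mathbf s_1^{-1}$.
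\end{exm}

\begin{lem}\label{le:faces}
We have $x_1R(\partial_0\s)\subseteq R(\s)$, and $R(\partial_i\s)\subseteq R(\s)$ for $i>0$.
\end{lem}

\begin{proof}
The corresponding inclusions for $N$ are clear. If $u\le v$, then each root in $\Pi(u)$ is a non-negative combination of $\Pi(v)$. This gives $\Omega(\partial_i\s)\subseteq\Omega(\s)$ for $i>0$.

Now let $\a\in R(\partial_0\s)$ and put $y:=x_2\cdots x_d$. Then $y'=x_{d+1}\cdot c^{-1}x_1c$, and both factors lie below $y'$. For $\b\in\Pi(x_i)$ with $2\le i\le d+1$, equation \eqref{eq:cox} gives $\langle\b,x_1(\a)\rangle=\langle\b,\a\rangle\ge0$. For $\b\in\Pi(x_1)$ it gives
\[ \langle\b,x_1(\a)\rangle=-\langle\a,\b\rangle=\langle c^{-1}(\b),\a\rangle, \]
and $c^{-1}(\b)$ is a root of $W_{y'}$. If this root is positive, then the right hand side is non-negative. Otherwise $\langle-,\b\rangle$ is a coordinate function by Lemma~\ref{le:proj}. It vanishes on $V_y$ by \eqref{eq:orth}, and hence on $V_J$, where $J$ is the support of $y$ in $c$. Since $N(\partial_0\s)\subseteq V_J$, we get $\langle\a,\b\rangle=0$. Thus $x_1(\a)\in\Omega(\s)$.
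\end{proof}

Suppose that the coherent edges of $\s$ form a connected graph on all its vertices. A wall which separates two vertices then separates the ends of a coherent edge. So Lemma~\ref{le:faces} shows that $\s$ is coherent.

\subsection*{Shortening a reflection}

The next lemma provides the induction step.

\begin{lem}\label{le:schofield}
Let $n\ge2$ and let $t\ll c$ be a reflection. There exist a root $\b\in\Pi(t')$ and a descending cover $t\lessdot v$ with $\Pi(v')=\Pi(t')\setminus\{\b\}$ such that one of the following holds.
\begin{enumerate}
\item $v=ts_\b$ and $\ell(s_\b)<\ell(t)$.
\item $v=s_{c(\b)}t$ and $\ell(s_{c(\b)})<\ell(t)$, where $c(\b)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $t'=s_{\b_1}\cdots s_{\b_m}$ with $\Pi(t')=\{\b_1,\ldots,\b_m\}$. Put $z:=s_{\b_1}$, $y:=tzt$ and $u:=tz=yt$. Then $u'\sqsubseteq t'$, so $t\ll u$ by Lemma~\ref{le:kreweras}. Thus $t$ is a non-simple reflection of the dihedral group $W_u$, and has there an alternating reduced word of length at least three. As $u$ is the product of the two simple reflections, either $z=tu$ or $y=ut$ is obtained by deleting two letters from one end of this word. By \eqref{eq:bruhat}, one of $y$ and $z$ is shorter than $t$. If $z$ is, then (1) holds with $v=u$.

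Assume that $\ell(y)<\ell(t)$. We have $c^{-1}yc=(t')^{-1}zt'$, so $y=s_{c(\gamma)}$ for
\[ \gamma:=s_{\b_m}\cdots s_{\b_2}(\b_1)=\sum_ka_k\b_k,\qquad a_1=1,\qquad a_k=-\sum_{i<k}a_i(\b_i,\b_k)\ge0. \]
Let $j$ be maximal with $a_j>0$, and put $\b:=\b_j$. Then $(\b,\b_k)=0$ for all $k>j$, so $t's_\b$ is standard in $t'$ with simple roots $\Pi(t')\setminus\{\b\}$. The element $v:=s_{c(\b)}t$ satisfies $v'=t's_\b$, so it is a descending cover of $t$ by Lemma~\ref{le:kreweras}.

By the same lemma, $c$ maps the positive roots of $W_{t'}$ onto the positive roots of $W_{ct}=cW_{t'}c^{-1}$. Hence $\Pi(ct)=c\,\Pi(t')$. The simple root $c(\b)$ occurs in $c(\gamma)$, so \eqref{eq:factor} gives $\ell(s_{c(\b)})\le\ell(y)<\ell(t)$.
\end{proof}

\begin{prop}\label{pr:coherent}
Every simplex of $K$ is coherent.
\end{prop}

\begin{proof}
It suffices to treat edges. Let $w=s_{\a_1}\cdots s_{\a_r}$ with $\Pi(w)=\{\a_1,\ldots,\a_r\}$, and put $\tau=[s_{\a_1}|\cdots|s_{\a_r}]$. Then $\Omega[w]=\Omega(\tau)$ and $N[w]\subseteq N(\tau)$. So $[w]$ is coherent if all the $[s_{\a_i}]$ are. It remains to treat a reflection $t=s_\a$, with $\a>0$, and we use induction on $\ell(t)$, for all Cartan spaces at once.

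We first reduce to the case $t\ll c$. Let $\bar t=c_J$ and $z:=t^{-1}c_J\le t'$. By Proposition~\ref{pr:boolean}, the set $\Pi(t')$ contains the $n-|J|$ roots of $\Pi(c_J')$, none of which lies in $V_J$. Since $V_z\subseteq V_J$ and there is no cancellation, the support of $z$ in $t'$ consists of roots in $V_J$. It therefore has at most $|J|-1=\ell_T(z)$ elements. Thus $z\sqsubseteq t'$ and $\Pi(t')=\Pi(z)\sqcup\Pi(c_J')$. As $\langle\Pi(c_J'),V_J\rangle=0$, the cone of $[t]$ formed in $V_J$ equals $\Omega[t]\cap V_J$. Since also $N[t]\subseteq V_J$, we may replace $V$ by $V_J$.

So let $t\ll c$. The case $n=1$ is trivial. Otherwise take $\b$ and $v$ from Lemma~\ref{le:schofield}. Both simple reflections of $W_v$ are shorter than $t$, by \eqref{eq:factor}, so $[v]$ is coherent.

In case (1) the triangle $\s=[t|s_\b]$ has the coherent edges $[v]$ and $[s_\b]$, so it is coherent. Moreover $\Omega(\s)=\Omega[t]$, because $\Pi(t')=\{\b\}\cup\Pi(v')$. Hence $[t]$ is coherent.

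In case (2) put $y:=s_{c(\b)}$. The triangle $\s=[y|t]$ has the coherent edges $[v]$ and $[y]$, so it is coherent. For $\xi\in V$ and $\eta\in\{\a\}\cup\Pi(v')$, equation \eqref{eq:cox} gives
\[ \langle c(\b),y(\xi)\rangle=-\langle\xi,c(\b)\rangle=\langle\b,\xi\rangle\quad\text{and}\quad\langle\eta,y(\xi)\rangle=\langle\eta,\xi\rangle. \]
Thus $\Omega(\s)=y\,\Omega[t]$. Since $yN[t]\subseteq N(\s)$, the edge $[t]$ is coherent.
\end{proof}

\section{Comparison with the Salvetti complex}

We now turn the signs of the previous section into a map from $K$ to the Salvetti complex, and prove the main results.

\subsection*{The Salvetti complex}

Let $C\subseteq V^*$ be the open fundamental chamber. The interior $U$ of the Tits cone consists of those linear forms that are positive on all but finitely many positive roots. It is convex, and the walls form a locally finite arrangement in $U$. The faces of this arrangement are the sets $wC_J$ with $W_J$ finite, where $C_J$ is the face of $C$ with stabiliser $W_J$.

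Let $\Sal(W)$ be the set of pairs $(F,D)$ consisting of a face $F$ and a chamber $D$ with $F\subseteq\overline D$. We put $(F_1,D_1)\le(F_2,D_2)$ if $F_2\subseteq\overline{F_1}$ and no wall containing $F_1$ separates $D_1$ from $D_2$. The group $W$ acts freely on the order complex, and the quotient $X=X(W)$ is the \emph{Salvetti complex}. We need the following facts \cite{CD1995,Sa1994}; see also \cite{Par2014}.
\begin{enumerate}
\item $X$ is a CW complex with one cell of dimension $|J|$ for each $J\subseteq E$ such that $W_J$ is finite. For any $J\subseteq E$, the pairs $(wC_I,wC)$ with $I\subseteq J$ give the subcomplex $X_J=X(W_J)$ formed by the cells of the subsets of $J$.
\item $\pi_1(X)=A(W)$, where $\mathbf s_i$ is represented by $(C,C)<(C_{\{e_i\}},C)>(s_iC,s_iC)$.
\end{enumerate}
Put $\partial X:=\bigcup_{J\subsetneq E}X_J$. If $W$ is infinite, then $X=\partial X$. If $W$ is finite, then $X$ is obtained from $\partial X$ by attaching an $n$-cell, and $X$ is aspherical by Deligne's theorem \cite{De1972}.

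\subsection*{The comparison map}

Let $\widehat K$ be the covering of $K$ associated with $G\to W$. Its simplices are the translates $\s=g[x_1|\cdots|x_d]$ with $g\in W$, having vertices $gx_1\cdots x_i$. We put $R(\s):=gR[x_1|\cdots|x_d]$.

Fix $\lambda\in C$, and let $f\colon\widehat K\to U$ be the map which is affine on simplices and sends a vertex $g$ to $g\lambda$. No vertex is mapped to a wall, so a wall meets $f(\s)$ exactly when it separates the images of two vertices. The previous section therefore gives the following.
\begin{itemize}
\item Each wall meeting $f(\s)$ has exactly one of its two roots in $R(\s)$.
\item Some $\theta\in V^*$ is positive on all of $R(\s)$.
\item If $\s$ is a face of $\tau$, then $R(\s)\subseteq R(\tau)$.
\end{itemize}

The walls subdivide each simplex into finitely many convex cells. These are the non-empty sets $\s^\circ\cap f^{-1}(F)$, where $\s^\circ$ is an open simplex and $F$ is a face in $U$; we denote them by $(\s,F)$. For each cell there is a unique chamber $D$ with $F\subseteq\overline D$ on which all roots in $R(\s)$ that vanish on $F$ are positive. It is found by moving a point of $F$ slightly in the direction $\theta$. We set
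\[ \psi(\s,F):=(F,D)\in\Sal(W). \]

Suppose that $(\s_2,F_2)$ lies in the closure of $(\s_1,F_1)$, and write $\psi(\s_i,F_i)=(F_i,D_i)$. Then $F_2\subseteq\overline{F_1}$ and $R(\s_2)\subseteq R(\s_1)$. A wall containing $F_1$ contains $F_2$, so it has a root in $R(\s_2)$, and this root is positive on both $D_1$ and $D_2$. Hence $(F_1,D_1)\le(F_2,D_2)$. So $\psi$ is order reversing, and defines a simplicial map on the barycentric subdivision of the cells. It is $W$-equivariant, and we obtain a map
\[ \Psi\colon K\longrightarrow X. \]

\begin{lem}\label{le:parabolic}
For $J\subseteq E$ the map $\Psi$ sends $K(c_J)$ to $X_J$, and the restriction is the comparison map for $V_J$.
\end{lem}

\begin{proof}
Let $\s$ be a simplex of $K(c_J)$, lifted to start at $1$. The points of $f(\s)$ are positive on $\Phi^+\setminus V_J$. The faces with this property are the $wC_I$ with $w\in W_J$ and $I\subseteq J$, and restriction to $V_J$ identifies them with the faces for $W_J$. It remains to compare the signs. If $\s$ has product $x$, then $x^{-1}c_J\le x'$, so $\Omega(\s)\cap V_J$ is contained in the cone of $\s$ formed in $V_J$. The two versions of $R(\s)$ are thus nested, and they are equal by Proposition~\ref{pr:coherent}.
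\end{proof}

\begin{thm}\label{th:iso}
The map $\Psi$ induces an isomorphism $G\to A(W)$, inverse to the map in Lemma~\ref{le:epi}.
\end{thm}

\begin{proof}
Since $R[s_i]=\{e_i\}$, the edge $[s_i]$ is sent to the loop representing $\mathbf s_i$. So the composite $A(W)\to G\to A(W)$ is the identity, and the first map is surjective.
\end{proof}

This proves Theorem~\ref{th:A}~(1); the uniqueness holds because the $\mathbf s_i$ generate $G$. We identify $G$ with $A(W)$ from now on.

\subsection*{The homotopy equivalence}

We will use the gluing lemma: if two CW complexes are covered by finite families of subcomplexes, and a map restricts to homotopy equivalences between all corresponding members and intersections, then it is a homotopy equivalence.

\begin{thm}\label{th:main}
The map $\Psi\colon K\to X$ is a homotopy equivalence. The union of the $K(c_J)$ with $W_J$ finite is a deformation retract of $K$.
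\end{thm}

\begin{proof}
We use induction on $n$. For $n\le1$ both spaces are points or circles, and Theorem~\ref{th:iso} applies. Let $n\ge2$.

By induction, Lemma~\ref{le:parabolic} and the gluing lemma, $\Psi$ restricts to a homotopy equivalence $\partial K\to\partial X$. In the same way, for $1<w<c$ the pair $(K(w),\partial K(w))$ is homotopy equivalent to $(X(W_w),\partial X(W_w))$. The latter has no relative cells of dimension less than $\ell_T(w)$. So the hypothesis of Proposition~\ref{pr:low} holds for $M=\bbZ G$.

By Theorem~\ref{th:iso} we can lift $\Psi$ to the universal covers. Let $\partial\widetilde K$ and $\partial\widetilde X$ be the preimages of $\partial K$ and $\partial X$. They are homotopy equivalent via the lift. Consider
\[ H_i(\partial\widetilde X)\cong H_i(\partial\widetilde K)\stackrel{a}\longrightarrow H_i(\widetilde K)\stackrel{b}\longrightarrow H_i(\widetilde X), \]
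where the composite is induced by the inclusion $\partial\widetilde X\subseteq\widetilde X$.

For $i\le n-2$ the composite is bijective, and $a$ is surjective by Proposition~\ref{pr:low}. Hence $b$ is bijective. For $i\ge n-1$ we have $H_i(\widetilde K)=0$ by Proposition~\ref{pr:top}. If $W$ is infinite, then the composite is the identity, and so $H_i(\widetilde X)=0$. If $W$ is finite, then $H_i(\widetilde X)=0$ by Deligne's theorem. Thus $b$ is bijective for all $i$, and $\Psi$ is a homotopy equivalence by Whitehead's theorem.

Finally, by the gluing lemma $\Psi$ also restricts to a homotopy equivalence from the union of the $K(c_J)$ with $W_J$ finite to $X$. The inclusion of this subcomplex in $K$ is therefore a homotopy equivalence, so the subcomplex is a deformation retract.
\end{proof}

\subsection*{Embeddings of Artin groups}

Let $w\in\NC$. By Theorem~\ref{th:iso}, the inclusion $K(w)\subseteq K$ induces a homomorphism $\iota_w\colon A(W_w)\to A(W)$. It lifts the inclusion $W_w\to W$ and sends $\mathbf u$ to $\mathbf u$ for all $u\le w$.

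\begin{thm}\label{th:embed}
Let $H$ be the preimage of $W_w$ in $A(W)$. There is a homomorphism $\pi\colon H\to A(W_w)$ such that $\pi\iota_w$ is the identity. In particular, $\iota_w$ is injective.
\end{thm}

\begin{proof}
Restriction $V^*\to V_w^*$ maps $U$ into the interior of the Tits cone of $W_w$, faces into faces, and chambers into chambers. This gives an order preserving $W_w$-equivariant map $\Sal(W)\to\Sal(W_w)$. Dividing by $W_w$ and taking fundamental groups yields $\pi$.

Let $\a\in\Pi(w)$. The only wall of $W_w$ which meets the segment from $\lambda$ to $s_\a\lambda$ is that of $\a$. Also $\a\in R[s_\a]$, by \eqref{eq:orth}. So the edge $[s_\a]$ is sent to the loop in $X(W_w)$ representing the standard generator for $\a$. Hence $\pi\iota_w$ fixes all standard generators.
\end{proof}

This completes the proof of Theorem~\ref{th:A}.

\begin{exm}
In type $\widetilde A_2$ take $w=s_1\cdot s_2s_3s_2$, as in \cite[Example~5.7]{HK2016}. The group $W_w$ is infinite dihedral and not parabolic. The theorem says that $\mathbf s_1$ and $\mathbf s_2\mathbf s_3\mathbf s_2^{-1}$ generate a free group of rank two.
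\end{exm}

We end by returning to the setting of \cite{HK2016}. For a generalised Cartan lattice $(\Gamma,E)$ we write $A(\Gamma,E)$ for the Artin group of its Weyl group.

\begin{cor}\label{co:functor}
A morphism $\phi\colon(\Gamma',E')\to(\Gamma,E)$ of generalised Cartan lattices induces an injective homomorphism $A(\Gamma',E')\to A(\Gamma,E)$, functorially in $\phi$. It lifts the embedding $\phi_*$ of Weyl groups, and sends the lift of a non-crossing partition $u$ to the lift of $\phi_*(u)$.
\end{cor}

\begin{proof}
By \cite[Theorem~1.1]{HK2016} the homomorphism $\phi_*$ identifies $\NC(\Gamma',E')$ with an interval $[1,w]$ in $\NC(\Gamma,E)$. So it identifies the interval complex of $(\Gamma',E')$ with $K(w)$. Now apply Theorems~\ref{th:iso} and \ref{th:embed}.
\end{proof}

\begin{cor}
Let $B$ be a finite dimensional hereditary algebra. The Artin group of $K_0(B)$ has a presentation with one generator $\mathbf t_M$ for each isomorphism class of exceptional modules $M$, and one relation $\mathbf t_M\mathbf t_N=\mathbf t_N\mathbf t_{R_N(M)}$ for each exceptional pair $(M,N)$, where $R_N(M)$ is the right mutation.
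\end{cor}

\begin{proof}
By Theorem~\ref{th:Wegener}, the group $G$ is generated by the lifts of the reflections in $\NC$, subject to the relations given by Hurwitz moves. By \cite[Proposition~4.6]{HK2016} these reflections correspond to the exceptional modules, and the Hurwitz moves to the mutations of exceptional pairs. Now apply Theorem~\ref{th:iso}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB2008} P. Abramenko and K. S. Brown, {\it Buildings. Theory and applications}, Graduate Texts in Math. {\bf 248}, Springer, New York, 2008.

\bibitem{ABW2007} C. A. Athanasiadis, T. Brady and C. Watt, Shellability of noncrossing partition lattices, Proc. Amer. Math. Soc. {\bf 135} (2007), 939--949.

\bibitem{BDSW2014} B. Baumeister, M. Dyer, C. Stump and P. Wegener, A note on the transitive Hurwitz action on decompositions of parabolic Coxeter elements, Proc. Amer. Math. Soc. Ser. B {\bf 1} (2014), 149--154.

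\bibitem{Be2003} D. Bessis, The dual braid monoid, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 36} (2003), 647--683.

\bibitem{BB1997} M. Bestvina and N. Brady, Morse theory and finiteness properties of groups, Invent. Math. {\bf 129} (1997), 445--470.

\bibitem{BJ2019} P. Biane and M. Josuat-Verg\`es, Noncrossing partitions, Bruhat order and the cluster complex, Ann. Inst. Fourier {\bf 69} (2019), 2241--2289.

\bibitem{Bj1980} A. Bj\"orner, Shellable and Cohen--Macaulay partially ordered sets, Trans. Amer. Math. Soc. {\bf 260} (1980), 159--183.

\bibitem{BW1996} A. Bj\"orner and M. L. Wachs, Shellable nonpure complexes and posets. I, Trans. Amer. Math. Soc. {\bf 348} (1996), 1299--1327.

\bibitem{BD2010} C. Bonnaf\'e and M. J. Dyer, Semidirect product decomposition of Coxeter groups, Comm. Algebra {\bf 38} (2010), 1549--1574.

\bibitem{BM2010} T. Brady and J. McCammond, Braids, posets and orthoschemes, Algebr. Geom. Topol. {\bf 10} (2010), 2277--2314.

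\bibitem{BW2002} T. Brady and C. Watt, $K(\pi,1)$'s for Artin groups of finite type, Geom. Dedicata {\bf 94} (2002), 225--250.

\bibitem{CD1995} R. Charney and M. W. Davis, Finite $K(\pi,1)$s for Artin groups, in {\it Prospects in topology}, 110--124, Ann. of Math. Stud. {\bf 138}, Princeton Univ. Press, 1995.

\bibitem{De1972} P. Deligne, Les immeubles des groupes de tresses g\'en\'eralis\'es, Invent. Math. {\bf 17} (1972), 273--302.

\bibitem{DPS2024} E. Delucchi, G. Paolini and M. Salvetti, Dual structures on Coxeter and Artin groups of rank three, Geom. Topol. {\bf 28} (2024), 4295--4336.

\bibitem{Deo1989} V. V. Deodhar, A note on subgroups generated by reflections in Coxeter groups, Arch. Math. {\bf 53} (1989), 543--546.

\bibitem{DG2017} F. Digne and T. Gobet, Dual braid monoids, Mikado braids and positivity in Hecke algebras, Math. Z. {\bf 285} (2017), 215--238.

\bibitem{Dy1990} M. J. Dyer, Reflection subgroups of Coxeter systems, J. Algebra {\bf 135} (1990), 57--73.

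\bibitem{HK2016} A. Hubery and H. Krause, A categorification of non-crossing partitions, J. Eur. Math. Soc. {\bf 18} (2016), 2273--2313.

\bibitem{IS2010} K. Igusa and R. Schiffler, Exceptional sequences and clusters, J. Algebra {\bf 323} (2010), 2183--2202.

\bibitem{LQ2021} A. M. Licata and H. Queffelec, Braid groups of type ADE, Garside monoids, and the categorified root lattice, arXiv:1703.06011.

\bibitem{MS2017} J. McCammond and R. Sulway, Artin groups of Euclidean type, Invent. Math. {\bf 210} (2017), 231--282.

\bibitem{OB2026} S. O'Brien, The dual Artin isomorphism for Artin groups of XL type, arXiv:2606.13296.

\bibitem{OA2026} OpenAI, Harmonic heights and the Artin $K(\pi,1)$ conjecture, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{Pa2021} G. Paolini, The dual approach to the $K(\pi,1)$ conjecture, arXiv:2112.05255.

\bibitem{PS2021} G. Paolini and M. Salvetti, Proof of the $K(\pi,1)$ conjecture for affine Artin groups, Invent. Math. {\bf 224} (2021), 487--572.

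\bibitem{Par2014} L. Paris, $K(\pi,1)$ conjecture for Artin groups, Ann. Fac. Sci. Toulouse Math. (6) {\bf 23} (2014), 361--415.

\bibitem{Re2024} S. Resteghini, Free products and the isomorphism between standard and dual Artin groups, preprint (2024).

\bibitem{Ri1996} C. M. Ringel, Exceptional objects in hereditary categories, An. \c St. Univ. Ovidius Constan\c ta Ser. Mat. {\bf 4} (1996), no.~2, 150--158.

\bibitem{Sa1994} M. Salvetti, The homotopy type of Artin groups, Math. Res. Lett. {\bf 1} (1994), 565--577.

\bibitem{We2026} P. Wegener, Prefixes of Coxeter elements are Coxeter elements of the reflection subgroups they generate, arXiv:2610.19755.

\end{thebibliography}
\end{document}
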